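\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Topology forces cylindrical singularities]{Topology forces cylindrical singularities in the level set flow of a generic hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, in every dimension, that if a closed hypersurface in $\R^{n+1}$ is not null-bordant over its $k$-type, then the level set flow of almost every nearby parallel hypersurface has a multiplicity one singularity modeled on $\Sph^j\times\R^{n-j}$ for some $j\le k$. We deduce sharp lower bounds for the entropy of a hypersurface in terms of its topology. For instance, when $n\ge 6$, entropy at most $\lambda(\Sph^1)$ implies the existence of a metric of positive scalar curvature, and entropy at most $\lambda(\Sph^{n-2})$ implies that the hypersurface is diffeomorphic to $\Sph^n$ or to a connected sum of copies of $\Sph^{n-1}\times\Sph^1$.
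\end{abstract}
\maketitle

\section{Introduction}
Mean curvature flow moves a hypersurface of $\R^{n+1}$ with normal velocity equal to its mean curvature vector:
\begin{equation}\label{MCF}
(\partial_t\mathbf x)^\perp=\mathbf H .
\end{equation}
Throughout, hypersurfaces are smooth and embedded. A closed hypersurface becomes singular in finite time, and the level set flow of Chen--Giga--Goto \cite{CGG} and Evans--Spruck \cite{ES} continues the evolution until it disappears. Huisken conjectured that, for generic initial data, every singularity is modeled on a cylinder $\Sph^j\times\R^{n-j}$, $1\le j\le n$, of multiplicity one \cite[Problem 8]{I2}. We call these singularities \emph{of type $j$}. The conjecture is known for mean convex data \cite{W3,W6}, for $n=2$ \cite{CCMS,CCS,BK}, and, under entropy bounds, for $n\le5$ \cite{CMS}.

Cylindrical singularities change the topology by surgeries \cite{SWX,BSW,DHS}. The conjecture therefore predicts that the topology of the initial hypersurface forces singularities of certain types to occur. White proved statements of this kind for mean convex flows \cite{W5}. We prove one for generic initial data in all dimensions, with no hypothesis on the mean curvature, the entropy or the other singularities.

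Call a closed connected $n$-manifold $\Sigma$ \emph{$k$-null} if there are a space $X$, obtained from $\Sigma$ by attaching cells of dimension at least $k+2$, and a compact parallelizable manifold $W$ with $\partial W=\Sigma$, such that the inclusion $\Sigma\to X$ extends over $W$. For example, an aspherical manifold is not $1$-null, a manifold with $H_j\neq0$ is not $\max\{j,n-j\}$-null, and no manifold is $n$-null. See Section \ref{EntSec}.

\begin{thm}\label{main}
Let $\{\Sigma_s\}_{|s|<1}$ be a smooth foliation of an open subset of $\R^{n+1}$ by closed connected hypersurfaces, and let $1\le k\le n$. If $\Sigma_0$ is not $k$-null, then for almost every $s$ the level set flow of $\Sigma_s$ has a singularity of type $j$ for some $j\le k$.
\end{thm}

The theorem does not exclude other singularities, so it does not prove Huisken's conjecture. It follows from a more precise statement, Theorem \ref{refined}, which also applies to the Colding--Minicozzi entropy $\lambda$. Write $\Lambda_k=\lambda(\Sph^k)$. Every closed hypersurface has $\lambda\ge\Lambda_n$, by Bernstein--L.~Wang \cite{BW1} and Zhu \cite{Zhu}, and it is a natural problem to find the sharp bound for a given topology. Hershkovits--White \cite{HW} proved such bounds in all dimensions for closed self-shrinkers, and Mramor--S.~Wang \cite{MW} treated mean convex hypersurfaces with $\lambda<\Lambda_{n-2}$. For general hypersurfaces there are the results of Bernstein--L.~Wang for $n\le3$ \cite{BW2,BW3} and of Chodosh--Mantoulidis--Schulze for $n\le5$ \cite{CMS}. For $n\ge6$ the results of \cite{CMS} are conditional on hypotheses about self-shrinkers and stable minimal cones. We need no such hypotheses.

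\begin{cor}\label{entropy}
Let $\Sigma\subset\R^{n+1}$ be a closed connected hypersurface with $\lambda(\Sigma)\le\Lambda_k$, where $1\le k\le n-1$. Then $\Sigma$ is $k$-null, and the following hold.
\begin{enumerate}
\item $H_j(\Sigma;M)=0$ for $n-k\le j\le k$ and every local coefficient system $M$.
\item $\Sigma$ is not aspherical, and no nonzero class in $H^n(\Sigma)$, with coefficients in any ring, is a product of classes of degree at most $k$.
\item If $n\ge 2k+3$, then $\Sigma$ bounds a parallelizable handlebody whose handles have index at most $n-k-1$. If $n\ge5$, then $\Sigma$ admits a metric of positive scalar curvature.
\item If $k=n-2$ and $n\ge6$, then $\Sigma$ is diffeomorphic to $\Sph^n$ or to a connected sum of copies of $\Sph^{n-1}\times\Sph^1$.
\end{enumerate}
\end{cor}

For $3\le n\le 5$ the conclusion of Item (4) is contained in \cite[Corollary 1.5]{CMS}, so it now holds in every dimension.

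\begin{rem}
These thresholds are sharp. Consider the tubes of radius $\rho\to0$ about a closed $(n-j)$-dimensional submanifold, $j\ge1$. They have bounded area ratios, and every limit of their translates and dilates is a hyperplane, a round $\Sph^j\times\R^{n-j}$ or the zero measure. So their entropies tend to $\Lambda_j$. Together with Item (2), this shows that for $r\ge2$ and $p_1+\dots+p_r=n$,
\[
\inf\{\lambda(\Sigma):\Sigma\subset\R^{n+1}\text{ is diffeomorphic to }\Sph^{p_1}\times\dots\times\Sph^{p_r}\}=\Lambda_{\max p_i},
\]
and that the infimum is not attained. For the $n$-torus it equals $\Lambda_1=\sqrt{2\pi/e}$.
\end{rem}

Our starting point is the method by which Bernstein and S.~Wang \cite{BWa} proved that low entropy flows in $\R^4$ stay connected. They evolve all leaves of a foliation by one solution $u$ of the level set equation, and recover the topology of a possibly fattening flow from the slabs $\{s_-\le u\le s_+\}$ between generic leaves. Following White \cite{W1}, they control regions of space-time by joining their points to earlier times. Their argument uses a description of all singularities, which is not available in general. We avoid this by letting the two walls of the slab approach each other slowly. Only those critical points of $u(\cdot,t)$ whose values move faster than the walls can then attach a cell to the slab, and we show that such points come from cylindrical singularities.

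The analysis is carried out on the smooth graphs used by Evans--Spruck to approximate $u$. It draws on the noncollapsing estimate of Andrews \cite{A}, in the form found by Andrews--Langford--McCoy \cite{ALM}, and on blow-up arguments of White \cite{W3} and Haslhofer--Kleiner \cite{HK} for mean convex flows. The closest precedent for our description of critical points is recent work of Colding--Minicozzi \cite{CM2}. For $n=2$, up to the first singular time and given uniqueness of tangent flows, they use the Jacobi field $1/|Du|$ to show that $u_t$ tends to zero at non-cylindrical singularities.

\section{Notation and background}
The Gaussian area and the entropy \cite{CM1} of a hypersurface $N\subset\R^{d+1}$ are
\[
F(N)=(4\pi)^{-d/2}\int_Ne^{-|x|^2/4}\,d\mathcal H^d,\qquad \lambda(N)=\sup_{\rho>0,\,y\in\R^{d+1}}F(\rho N+y).
\]
A bound on $\lambda(N)$ is equivalent to a bound $\mathcal H^d(N\cap B_r(x))\le Cr^d$ for all balls, and it makes the tails of Gaussian integrals uniformly small. We have $\Lambda_j=F(\sqrt{2j}\,\Sph^j\times\R^{d-j})$, and $\Lambda_1>\Lambda_2>\cdots$ by \cite{Stone}.

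A \emph{flow} $N=\{N_t\}$ is a smooth, properly embedded solution of \eqref{MCF} in $\R^{d+1}$ with a unit normal $\nu$, defined on a time interval that is unbounded above. We write $A=D\nu$, with eigenvalues $\kappa_1\le\dots\le\kappa_d$ and trace $H$. With $\Box=\partial_t-\Delta$,
\begin{equation}\label{evol}
\Box x=0,\quad \Box|x|^2=-2d,\quad \Box\nu=|A|^2\nu,\quad\Box A=|A|^2A,\quad \Box H=|A|^2H .
\end{equation}
A \emph{Jacobi field} is a solution of $\Box w=|A|^2w$. We denote by $\rho N$ the parabolic dilation of $N$ by $\rho$. If $N$ passes through the space-time origin, set $\Theta_N(r)=F(r^{-1}N_{-r^2})$.

A sequence of flows, or of subsets of space-time, \emph{converges to a cylinder of type $j$} if it converges smoothly and with multiplicity one, on compact subsets of $\{t<0\}$, to a rotation of $\sqrt{-2jt}\,\Sph^j\times\R^{d-j}$. Here $1\le j\le d$. A level set flow has a \emph{singularity of type $j$} at a point if every sequence of parabolic dilations about that point, with factors tending to infinity, has a subsequence that converges to a cylinder of type $j$.

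We use the following results about flows of bounded entropy.
\begin{enumerate}
\item[(F1)] (Monotonicity \cite{H,I1,W2}.) The entropy is nonincreasing in time and $\Theta_N$ is nondecreasing. If $\phi\ge0$ has compact support in space and $\Box\phi\le0$, then $\phi(0,0)\le(4\pi)^{-d/2}\int_{N_{-1}}\phi\, e^{-|x|^2/4}$. If $\Theta_{N^i}(r)\to\Theta$ for every $r>0$, then a subsequence of the $N^i$ converges as Brakke flows, and for $t<0$ the limit is $\sqrt{-t}\,V$ for an $F$-stationary integral varifold $V$ with $F(V)=\Theta$.
\item[(F2)] (Local regularity \cite{W4}.) Gaussian density ratios close to $1$ give local curvature bounds. In particular, Brakke convergence of flows to a smooth limit of multiplicity one is smooth.
\item[(F3)] (Frankel property \cite[Corollary C.4]{CCMS}; see also \cite[Section 2]{CMS}.) The supports of two nonzero $F$-stationary integral $d$-varifolds in $\R^{d+1}$ of finite entropy intersect.
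\item[(F4)] (\cite{H}, \cite[Theorem 0.17]{CM1}.) A smooth, complete, embedded self-shrinker with polynomial volume growth and $H\ge0$ is a hyperplane or a rotation of $\sqrt{2j}\,\Sph^j\times\R^{d-j}$.
\end{enumerate}

The next definition is the usual noncollapsing condition with $H$ replaced by an arbitrary positive Jacobi field.

\begin{defn}
Fix $\Lambda<\infty$. A \emph{noncollapsed pair} $(N,w)$ consists of a flow with $\lambda(N_t)\le\Lambda$ and a positive Jacobi field $w$ such that
\begin{equation}\label{nc}
2\,|\langle x-y,\nu(x,t)\rangle|\le w(x,t)\,|x-y|^2\qquad\text{for all $t$ and all }x,y\in N_t .
\end{equation}
\end{defn}

Condition \eqref{nc} implies $|\kappa_i|\le w$, and so $|H|\le d\,w$. It is preserved when $\nu$ is reversed, and when $N$ is dilated by $\rho$ and $w$ is divided by $\rho$. The ratio $w/H$ is scale invariant. We set
\[
P^-(r)=\overline{B}_r(0)\times[-r^2,0],\qquad m_N(r)=\inf_{N\cap P^-(r)\cap\{H>0\}}\frac wH\ \ge\frac1d .
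\]

\section{Noncollapsed pairs}
In this section we show that an eternal noncollapsed pair is convex in the past of any point where $H>0$. We begin by showing that $1/w$ controls the regularity scale.

\begin{lem}\label{flat}
Let $(N^i,w_i)$ be noncollapsed pairs that are defined for $t\ge-1$ and pass through the origin. If $\delta_i=w_i(0,0)\to0$, then a subsequence of the $N^i$ converges smoothly on $\{t>-1\}$ to a static hyperplane of multiplicity one.
\end{lem}
\begin{proof}
Let $G_i=N^i_{-1}\cap\{w_i\le\delta_i^{1/2}\}$. By \eqref{evol}, the function
\[
\phi=\Big(1-\delta_i^{-1/2}w_i-\delta_i\big(|x|^2+2d(t+1)\big)\Big)_+^3
\]
satisfies $\Box\phi\le0$. So (F1) gives $F(G_i)\ge1-o(1)$. In particular, the $G_i$ meet a fixed ball. Choose a point of $G_i$ in this ball, and pass to a subsequence so that the affine tangent planes at these points converge to a hyperplane $L$. By \eqref{nc}, all limit points of the $N^i_{-1}$ lie in $L$.

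The tangent planes along any other bounded sequence of points of $G_i$ also converge to $L$. Otherwise, along a subsequence, the $N^i_{-1}$ would accumulate only on the intersection of two distinct hyperplanes, and the area bounds would give $F(N^i_{-1})\to0$.

Discard from $N^i_{-1}$ and $G_i$ the points at distance greater than $1$ from $L$; these leave every compact set. Let $\Pi$ be the orthogonal projection to $L$. By \eqref{nc} and the convergence of the tangent planes, for each $R$ and all large $i$,
\begin{equation}\label{cone}
|x-y|\le2\,|\Pi x-\Pi y|\qquad\text{for }x\in G_i\cap B_R,\ y\in N^i_{-1}\cap B_R .
\end{equation}
Thus, on bounded sets, $\Pi$ is injective on $G_i$ and its Jacobian tends to $1$. The closed sets $E_i=\Pi(G_i)$ therefore satisfy $F(E_i)\ge1-o(1)$. As $F(L)\le1$, the measure of $L\setminus E_i$ in any bounded set tends to zero.

Fix a disc $D\subset L$. The function $\dist(\cdot,E_i)$ tends to zero uniformly on $D$. By Vitali's lemma there are disjoint open discs in $L$, with centers $a_l\in D\setminus E_i$ and radii $r_l=\dist(a_l,E_i)$, whose fivefold dilates cover $D\setminus E_i$. The disjoint discs lie in $L\setminus E_i$, so $\sum_lr_l^d\to0$. By \eqref{cone}, the part of $N^i_{-1}$ over the $l$th dilated disc lies in a ball of radius $12r_l$, and the part over $D\cap E_i$ lies in $G_i$. Hence the area of $N^i_{-1}\setminus G_i$ over $D$ is at most $C\sum_l r_l^d$, which tends to zero.

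We have shown that $N^i_{-1}\to L$ as measures, with multiplicity one. By monotonicity, the Gaussian density ratios of $N^i$ centered in a compact subset of $\{t>-1\}$ are at most $1+o(1)$. By (F2), a subsequence converges smoothly. The limit contains the origin and all of its density ratios equal $1$, so it is a static hyperplane of multiplicity one.
\end{proof}

\begin{cor}\label{reg}
There are constants $\theta\in(0,1)$ and $C_0,C_1,\dots$, depending only on $d$ and $\Lambda$, with the following property. Let $(N,w)$ be a noncollapsed pair defined for $t\ge t_0-r^2$, with $w(x_0,t_0)\le1/r$. Then, for $|t-t_0|\le\theta^2r^2$, the hypersurface $N_t$ contains a graph over the disc of radius $2\theta r$ in $T_{x_0}N_{t_0}$, and this graph contains $N_t\cap B_{\theta r}(x_0)$. It has slope at most $1$ and satisfies $|\nabla^lA|\le C_lr^{-1-l}$.
\end{cor}
\begin{proof}
Given any sequence of such pairs and any $\theta_i\to0$, dilate by $(4\theta_ir_i)^{-1}$ about the base points and apply Lemma \ref{flat}. By contradiction, this gives a $\theta$ for which the graphical description and a bound for $r|A|$ hold on a slightly larger region. The remaining bounds are the interior estimates of \cite{EH2}.
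\end{proof}

The next result is the main step. It identifies a self-similar limit, which could a priori be singular, from the behavior of $w/H$.

\begin{prop}\label{cyl}
Let $(N^i,w_i)$ be noncollapsed pairs through the origin, defined for $t\ge-T_i$ with $T_i\to\infty$. Suppose that $|A_i|(0,0)\to\infty$, and that there are finite constants $\Theta$ and $m$ such that
\[
\Theta_{N^i}(r)\to\Theta\quad\text{and}\quad m_{N^i}(r)\to m\qquad\text{for every }r>0 .
\]
Then a subsequence converges to a cylinder of type $j$, where $\Lambda_j=\Theta$, and the normals converge to its outward normal.
\end{prop}
\begin{proof}
Choose $R_i\to\infty$ slowly, with $R_i^2\le T_i/2$, and positive $\delta_i\to0$, so that
\[
m-\delta_i\le m_{N^i}(R_i)\le m_{N^i}(1/R_i)<m+\delta_i .
\]
Pick $p_i\in P^-(1/R_i)$ at which $0<w_i/H_i<m+\delta_i$. Since $|A_i|(0,0)\to\infty$, Corollary \ref{reg} gives $w_i(p_i)\to\infty$. Hence $H_i(p_i)\to\infty$.

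We first find a bounded sequence of points $q_i\in N^i\cap\{t\le0\}$ with
\begin{equation}\label{qi}
H_i(q_i)=1\quad\text{and}\quad w_i(q_i)\to m .
\end{equation}
We omit the index $i$ where convenient. On $\{H>0\}$ let $\mathcal L=\Box-2\nabla\log H\cdot\nabla$. By \eqref{evol},
\[
\mathcal L\Big(\frac wH\Big)=0,\qquad\mathcal L\Big(\frac1H\Big)=-\frac{|A|^2}{H}\le-\frac Hd .
\]
The function $b=(1+|x|^2-t)^{1/2}$ satisfies $|\nabla b|\le1$ and $\Box b\ge-(d+1)$ for $t\le0$. At points of $P^-(R_i)$ where
\begin{equation}\label{range}
H\ge1\quad\text{and}\quad w\le(m+1)H ,
\end{equation}
Corollary \ref{reg} gives $|\nabla H|\le CH^2$ with $C=C(d,\Lambda,m)$, and so $\mathcal Lb\ge-(d+1+2C)H$. Fix $K>d(d+1+2C)$ and set
\[
\Phi=\frac wH+\delta_i\Big(b-\frac KH\Big).
\]
Then $\mathcal L\Phi>0$ at the points of $P^-(R_i)$ where \eqref{range} holds.

Let $q_i$ minimize $\Phi$ on the compact set $N^i\cap P^-(R_i)\cap\{H\ge1\}$. From $\Phi(q_i)\le\Phi(p_i)\le m+3\delta_i$ and $w/H\ge m-\delta_i$ we obtain
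\[
b(q_i)\le K+4,\qquad \frac wH(q_i)\le m+(K+3)\delta_i .
\]
So, for large $i$, the point $q_i$ satisfies \eqref{range} and is not on the parabolic boundary of $P^-(R_i)$. If $H(q_i)>1$, then minimality gives $\mathcal L\Phi(q_i)\le0$, a contradiction. This proves \eqref{qi}.

Pass to a subsequence so that $q_i\to q$, the normals at $q_i$ converge, and the flows converge to a Brakke flow as in (F1). For $t<0$ its support is $\sqrt{-t}\,\spt V$. The Jacobi fields
\[
\psi_i=w_i-(m-\delta_i)H_i
\]
are nonnegative on $P^-(R_i)$. Call a space-time point $Y$ \emph{good} if it is a limit of points $Y_i\in N^i\cap\{t\le0\}$ with $w_i(Y_i)$ bounded and $\psi_i(Y_i)\to0$. By \eqref{qi}, $q$ is good.

Suppose that $Y$ is good and $\limsup w_i(Y_i)<1/r$. By Corollary \ref{reg}, the convergence is smooth and of multiplicity one in the parabolic $\theta r$-neighborhood of $Y$. By the parabolic Harnack inequality, $\psi_i\to0$ locally uniformly on the part of this neighborhood that is strictly earlier than $Y$. So all points of the limit in that part are good. In particular, near $q$ there is a good point $(x_1,t_1)$ with $t_1<0$ and $H>0$.

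At any good point $(x,t)$ with $t<0$, self-similarity gives
\begin{equation}\label{wbound}
0\le\lim w_i(Y_i)=mH(x,t)=\frac{m\langle x,\nu\rangle}{2|t|}\le\frac{m|x|}{2|t|}.
\end{equation}
We may therefore always take $r=(1+m|x|/|t|)^{-1}$, which is locally bounded below. It follows that, along any compact path in the support that starts at $(x_1,t_1)$ and on which time strictly decreases, every point is good.

Let $\Upsilon$ be the path component of $x_1/\sqrt{-t_1}$ in $\spt V$. For $t<t_1$, every point of $\sqrt{-t}\,\Upsilon$ is reached by such a path, and the normals converge along the path. By the lower bound for $r$, the set $\Upsilon$ is open and closed in $\spt V$. It is a smooth, properly embedded self-shrinker on which $V$ has multiplicity one, and $H\ge0$ on it by \eqref{wbound}. The remainder of $V$ is $F$-stationary and disjoint from $\Upsilon$, so it vanishes by (F3). As $H(x_1,t_1)>0$, (F4) shows that $\Upsilon$ is a cylinder with its outward normal. The convergence is smooth for all $t<0$ by (F2), and $F(\Upsilon)=\Theta$.
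\end{proof}

We also need a computation from Hamilton's strong maximum principle \cite{Ham}.

\begin{lem}\label{parallel}
Let $T\ge0$ be a field of symmetric endomorphisms on an open subset of a flow. If $T$ has constant rank and $\Box T=|A|^2T$, then $\ker T$ is parallel in each time slice.
\end{lem}
\begin{proof}
Let $v$ be a local section of $\ker T$. Differentiating $Tv=0$ gives
\[
0=\langle(\Box T)v,v\rangle=-2\sum_l\langle T\nabla_lv,\nabla_lv\rangle ,
\]
and so $\nabla_lv\in\ker T$.
\end{proof}

\begin{prop}\label{convex}
Let $(N,w)$ be a noncollapsed pair through the origin, defined for all $t\in\R$, with $H(0,0)>0$. Then $A\ge0$ for $t\le0$. Moreover, for some sequence $R_i\to\infty$, the flows $R_i^{-1}N$ converge to a cylinder of type $j$, where $\Lambda_j=\lim_{r\to\infty}\Theta_N(r)$.
\end{prop}
\begin{proof}
The functions $\Theta_N$ and $m_N$ are monotone and bounded. So, for any $R_i\to\infty$, Proposition \ref{cyl} applies to $R_i^{-1}N$. This proves the second claim and shows that, along a subsequence, $\nu$ converges to the outward normal of the cylinder. If $H<0$ at some point with $t\le0$, then Proposition \ref{cyl} also applies to this subsequence with the normal $-\nu$. Then $-\nu$ converges to the outward normal as well, which is absurd. Hence $H\ge0$ for $t\le0$.

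Let $\ell=\sup_{t\le0}(-\kappa_1/w)\le1$ and suppose that $\ell>0$. Translate the points of a maximizing sequence to the origin and dilate so that $w_i(0,0)=1$. By Corollary \ref{reg}, a subsequence of the resulting flows converges smoothly in a backward parabolic neighborhood of the origin. The limit has $H\ge0$ and $\kappa_1(0,0)=-\ell$. By the Harnack inequality we may assume that, for $t<0$, the $w_i$ converge smoothly to a Jacobi field $w_\infty$.

By \eqref{evol}, the functions $\ell w_i+\kappa_1$ are nonnegative viscosity supersolutions of the heat equation, and their values at the origin tend to zero. The weak Harnack inequality gives $\ell w_\infty+\kappa_1=0$ for $t<0$. So $T=A+\ell w_\infty I$ is nonnegative and solves $\Box T=|A|^2T$, and its kernel is the eigenspace of $\kappa_1$. Choose an open set on which $\kappa_1<0$ and $T$ has constant rank. There $\kappa_d>0$, because $H\ge0$. By Lemma \ref{parallel}, a plane spanned by a vector in $\ker T$ and a vector orthogonal to $\ker T$ has zero sectional curvature. The Gauss equation then gives $\kappa_1\kappa_d=0$, a contradiction.
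\end{proof}

\section{Critical points of the approximate level set functions}\label{CritSec}
Let $\{\Sigma_s\}$ be as in Theorem \ref{main}, labeled so that $s$ increases inward, and fix $a\in(0,1)$. Choose a smooth nondecreasing function $\chi$ that is the identity near $[-a,a]$ and is constant near $-1$ and near $1$. Let $u_0=\chi(s)$ on $\Sigma_s$, and extend $u_0$ by constants to $\R^{n+1}$. After a dilation we may assume that $\|D^2u_0\|\le1$.

For $\sigma>0$, let $u^\sigma$ be the bounded smooth solution of
\[
u^\sigma_t=\Big(\delta_{ij}-\frac{u^\sigma_iu^\sigma_j}{\sigma^2+|Du^\sigma|^2}\Big)u^\sigma_{ij},\qquad u^\sigma(\cdot,0)=u_0 .
\]
For fixed $\sigma$, its first and second derivatives are bounded \cite{EH1}. By \cite[Section 4]{ES}, as $\sigma\to0$ the $u^\sigma$ converge locally uniformly on $\R^{n+1}\times[0,\infty)$ to the viscosity solution $u$ of the level set equation. For $|s|\le a$, the set $\Gamma^s=\{u=s\}$ is the level set flow of $\Sigma_s$. Outside a compact subset of space-time, $u=\min u_0<-a$.

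From now on $d=n+1$. The graphs $N^\sigma_t$ of $u^\sigma(\cdot,t)/\sigma$ form a flow in $\R^{d+1}$. With the upward normal,
\begin{equation}\label{graph}
w:=\frac{\langle\nu,e_{d+1}\rangle}{\sigma}=\frac1{\sqrt{\sigma^2+|Du^\sigma|^2}}
\end{equation}
is a positive Jacobi field, and $H=-u^\sigma_t\,w$. The computation in the next proof is essentially that of \cite{A,ALM}. We include it because the graphs are not compact.

\begin{lem}\label{graphs}
Each $(N^\sigma,w)$ is a noncollapsed pair, with $\Lambda$ independent of $\sigma$. In particular, $|u^\sigma_t|\le d$.
\end{lem}
\begin{proof}
The graph $N^\sigma_0$ consists of two flat pieces and the image, under a fixed bi-Lipschitz map, of the product of $\Sigma_0$ with the monotone curve $z=\chi(s)/\sigma$. So its area ratios are bounded independently of $\sigma$. The entropy bound follows from (F1).

Let $Z(x,y,t)=2\langle x-y,\nu(x,t)\rangle/|x-y|^2$ for distinct $x,y\in N^\sigma_t$. At $t=0$, Taylor's theorem and $\|D^2u_0\|\le1$ give $|Z|\le w$. For fixed $\sigma$, the function $Z$ is bounded and tends to zero as $|x-y|\to\infty$. Its limits on the diagonal are the normal curvatures. Fix $K>d+\sup|A|^2$ and $\eta>0$, and let $\phi=w+\eta e^{Kt}(1+|x|^2)^{1/2}$. Then
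\begin{equation}\label{strict}
\Box\phi>|A|^2\phi .
\end{equation}
We claim that $\sup_yZ<\phi$ everywhere. If not, there is a first time $t>0$ at which equality holds at some point $x$. By \eqref{evol} and \eqref{strict}, $\phi I-A$ cannot acquire a null vector there. So all $\kappa_i(x)<\phi(x)$, and the supremum is attained at some $y\neq x$.

Set $R=1/\phi$ and $c=x-R\nu$. Up to time $t$, the function $G=\frac12(|y-c|^2-R^2)$ is nonnegative, and it vanishes at $(x,y,t)$. There $y-c=R\mu$, where $\mu\neq\nu$ is a unit normal to $N_t^\sigma$ at $y$. Let $e_i$ be orthonormal principal directions at $x$, and let subscripts on $R$ and $c$ denote derivatives. Then $c_i=(1-R\kappa_i)e_i-R_i\nu$, and the vanishing of $\nabla_xG$ says that $\langle\mu,c_i\rangle=-R_i$. Equivalently,
\begin{equation}\label{first}
(1-R\kappa_i)\langle\mu,e_i\rangle=-(1-\langle\mu,\nu\rangle)R_i .
\end{equation}
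The vectors $f_i=(c_i+R_i\mu)/(1-R\kappa_i)$ therefore form an orthonormal basis of the tangent space at $y$, and $|f_i-c_i|^2=R^2\kappa_i^2+R_i^2$.

Move $x$ and $y$ along geodesics with velocities $e_i$ and $f_i$, and let $G_{ii}\ge0$ be the resulting second derivative of $G$. Since $\Box y=0$,
\[
0\ge R^{-1}\Big(\partial_tG-\sum_iG_{ii}\Big)=-\langle\mu,\Box c\rangle-\Box R-R|A|^2 .
\]
By \eqref{evol}, $\Box c=-(\Box R+R|A|^2)\nu+2\sum_i\kappa_iR_ie_i$. We substitute this, use \eqref{first}, and divide by $1-\langle\mu,\nu\rangle>0$ to get
\[
\Box R+R|A|^2\ge2\sum_i\frac{\kappa_iR_i^2}{1-R\kappa_i}\ge-\frac{2|\nabla R|^2}{R}.
\]
This says that $\Box\phi\le|A|^2\phi$, contrary to \eqref{strict}. Letting $\eta\to0$ gives $Z\le w$. The same argument applies to $-\nu$.
\end{proof}

Let $\mathcal E$ be the set of values that $u$ takes at its local maxima and minima in $\R^{n+1}\times(0,\infty)$. This set is countable, since each such value is the maximum or minimum of $u$ on a member of a countable basis.

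\begin{prop}\label{critical}
Let $\sigma_i\to0$ and $(x_i,t_i)\to(x_0,t_0)$, and suppose that
\[
Du^{\sigma_i}(x_i,t_i)=0,\qquad|u^{\sigma_i}_t(x_i,t_i)|\ge\epsilon>0,\qquad s:=u(x_0,t_0)\in[-a,a]\setminus\mathcal E .
\]
Then $t_0>0$, and there is a $j\in\{1,\dots,n\}$ such that:
\begin{enumerate}
\item $\Gamma^s$ has a singularity of type $j$ at $(x_0,t_0)$, and $\lambda(\Sigma_s)\ge\Lambda_j$;
\item for infinitely many $i$, the matrix $u^{\sigma_i}_tD^2u^{\sigma_i}$ has at least $j+1$ positive eigenvalues at $(x_i,t_i)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $s_i=u^{\sigma_i}(x_i,t_i)$, so that $s_i\to s$. Translate $N^{\sigma_i}$ in space-time to obtain
\[
N^i=\{(x,z,t):u^{\sigma_i}(x_i+x,t_i+t)=s_i+\sigma_iz\},
\]
which has a horizontal tangent plane at the origin. The initial slices $N^i_{-t_i}$ converge locally smoothly to $(\Sigma_s-x_0)\times\R$. Suppose that $t_0=0$. By pseudolocality \cite[Theorem 1.5]{INS}, near the origin the flows remain Lipschitz graphs over a vertical hyperplane for a definite time. This is impossible, so $t_0>0$.

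As $s\notin\mathcal E$, every point of $\Gamma^s$ at a positive time is a limit of points where $u>s$ and of points where $u<s$. By the intermediate value theorem,
\begin{equation}\label{hausdorff}
N^i\to\big(\Gamma^s-(x_0,t_0)\big)\times\R\qquad\text{locally in the Hausdorff sense on }\{t>-t_0\}.
\end{equation}
Orient $N^i$ so that $H>0$ at the origin. Then $H_i(0,0)\ge\epsilon/\sigma_i\to\infty$ and $1/d\le m_{N^i}\le1/\epsilon$. Pass to a subsequence so that $\mathbf e=\nu_i(0,0)=\pm e_{d+1}$ is constant and, by Helly's theorem, the monotone functions $\Theta_{N^i}$ and $m_{N^i}$ converge pointwise for small $r$. Let $\Theta$ and $m$ be the limits as $r\to0$ of the two limit functions. Monotonicity gives
\[
\Theta\le\lim_i\Theta_{N^i}(\sqrt{t_i})\le\lambda(\Sigma_s).
\]

Let $r_l\to0$. Choose $i_l$ so that, for $i\ge i_l$, we have $r_lH_i(0,0)\ge l$, and $\Theta_{N^i}$ and $m_{N^i}$ are within $1/l$ of their pointwise limits at the radii $r_l^2$ and $r_l^{1/2}$. By monotonicity, for every choice of indices $i(l)\ge i_l$, the flows $r_l^{-1}N^{i(l)}$ satisfy the hypotheses of Proposition \ref{cyl}. Hence $\Theta=\Lambda_j$ for some $j$. Moreover, on any compact subset of $\{t<0\}$ and for large $l$, all of the flows $r_l^{-1}N^i$ with $i\ge i_l$ are graphs over cylinders of type $j$, with any given number of derivatives as small as we please.

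Letting $i\to\infty$ with $l$ fixed, we see from \eqref{hausdorff} that the same is true of the sets $r_l^{-1}(\Gamma^s-(x_0,t_0))\times\R$. So a subsequence of these sets converges to a cylinder of type $j$. This cylinder is invariant under vertical translations. Thus $j\le n$, and Item (1) follows.

For Item (2), consider the flows $\sigma_i^{-1}N^i$. By \eqref{graph}, their Jacobi fields are $\langle\nu,\mathbf e\rangle\le1$, and at the origin
\begin{equation}\label{hess}
H\ge\epsilon,\qquad HA=\big(u^{\sigma_i}_tD^2u^{\sigma_i}\big)(x_i,t_i).
\end{equation}
By \eqref{nc}, a subsequence converges smoothly, with multiplicity one, to an eternal flow of bounded curvature. Let $\hat N$ be its component through the origin. By the maximum principle, a bounded Jacobi field on $\hat N$ that vanishes at one time vanishes at all later times. Together with the strong maximum principle, this gives $\langle\nu,\mathbf e\rangle>0$ on $\hat N$.

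Proposition \ref{convex} now shows that $A\ge0$ for $t\le0$, and that some sequence $R_l^{-1}\hat N$ converges to a cylinder of type $j'$. For any $R>0$ and small $r>0$,
\[
\Theta_{\hat N}(R)\le\liminf_i\Theta_{N^i}(\sigma_iR)\le\lim_i\Theta_{N^i}(r).
\]
So $\Lambda_{j'}\le\Theta=\Lambda_j$, that is, $j'\ge j$.

Let $p$ be the largest dimension of $\ker A$ on $\hat N\cap\{t\le0\}$, and suppose that it is attained at time $t'$. The function $\kappa_1+\dots+\kappa_p$ is a nonnegative viscosity supersolution of the heat equation. So $\dim\ker A=p$ everywhere for $t<t'$. By Lemma \ref{parallel}, this kernel is parallel on $\hat N_t$. As $A$ vanishes on it, it is a fixed subspace $V_t\subset\R^{d+1}$. For $v\in V_t$, the Jacobi field $\langle\nu,v\rangle$ vanishes at time $t$, and hence at the origin. Thus $V_t\perp\mathbf e$.

A subsequence of the $V_{-R_l^2}$ converges to a $p$-dimensional subspace that is orthogonal to $\mathbf e$ and lies in the axis of the cylinder. The vector $\mathbf e$ also lies in the axis, because $\langle\nu,\mathbf e\rangle\ge0$ on the cylinder. Hence $p+1\le d-j'$. So $A(0,0)$ has at least $d-p\ge j+1$ positive eigenvalues, and Item (2) follows from \eqref{hess}.
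\end{proof}

\section{Proof of Theorem \ref{main}}
We prove the following refinement.

\begin{thm}\label{refined}
Let $\{\Sigma_s\}_{|s|<1}$ be a smooth foliation of an open subset of $\R^{n+1}$ by closed connected hypersurfaces, and let $1\le k\le n$. At least one of the following holds.
\begin{enumerate}
\item[(A)] For almost every $s$, the level set flow of $\Sigma_s$ has a singularity of type $j$ for some $j\le k$, and $\lambda(\Sigma_s)\ge\Lambda_k$.
\item[(B)] For some $a\in(0,1)$ there is a compact domain with corners $X\subset\R^{n+1}\times[0,\infty)$ whose boundary consists of $X_0=\bigcup_{|s|\le a}\Sigma_s\times\{0\}$ and two disjoint hypersurfaces $W_\pm$ with $\partial W_\pm=\Sigma_{\pm a}\times\{0\}$. Up to homotopy equivalence, $X$ is obtained from $X_0$ by attaching finitely many cells of dimension at least $k+2$.
\end{enumerate}
\end{thm}

In case (B), $X_0$ is a product of $\Sigma_0$ with an interval. The component of $W_+$ that contains $\partial W_+$ is a two-sided hypersurface of $\R^{n+2}$ with nonempty boundary, so it is parallelizable. Hence $\Sigma_0$ is $k$-null, and Theorem \ref{main} follows.

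\begin{proof}
Fix $a\in(0,1)$ and use the notation of Section \ref{CritSec}. Choose $Q=\overline B_R\times[0,T]$ so large that $u<-a$ outside a compact subset of $B_R\times[0,T)$. Call a point of $Q$ \emph{$\epsilon$-bad for $u^\sigma$} if, at that point, $Du^\sigma=0$, $|u_t^\sigma|\ge\epsilon$, and $u^\sigma_tD^2u^\sigma$ has at most $k+1$ positive eigenvalues. Let $S_\epsilon$ be the set of $s\in[-a,a]$ of the form $\lim u^{\sigma_i}(p_i)$, where $\sigma_i\to0$ and $p_i$ is $\epsilon$-bad for $u^{\sigma_i}$. The sets $S_\epsilon$ are closed, and they increase as $\epsilon$ decreases. Let $S$ be their union.

By Proposition \ref{critical}, every $s\in S\setminus\mathcal E$ satisfies the conclusion of (A). So (A) holds if, for every $a$, the set $S$ has full measure in $[-a,a]$. Suppose that this fails for some $a$. Then there are $c\in(-a,a)$, $\mu>0$ and compact sets
\[
E_-\subset(-a,c)\setminus S,\qquad E_+\subset(c,a)\setminus S,
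\]
each of measure at least $\mu$.

Fix $0<\epsilon<\min\{1,\mu/T\}$. Choose a smooth function $g:\R\to[\epsilon,d+1]$ that equals $\epsilon$ on $E_\pm$ and equals $d+1$ near $S_\epsilon$. Define the walls $\gamma_\pm$ by
\[
\gamma_\pm'=\mp g(\gamma_\pm),\qquad\gamma_\pm(0)=\pm a .
\]
Each needs time at least $\mu/\epsilon>T$ to reach $c$. So $-a\le\gamma_-<c<\gamma_+\le a$ on $[0,T]$.

Now fix $\sigma$ so small that $u^\sigma<-a$ on the top and side of $Q$, and that $g(u^\sigma)=d+1$ at every $\epsilon$-bad point where $|u^\sigma|\le a$. This is possible by the definition of $S_\epsilon$. On $Q$ set
\[
f_+=u^\sigma-\gamma_+(t),\qquad f_-=\gamma_-(t)-u^\sigma .
\]
Both functions have the following property:
\begin{equation}\label{index}
f=0,\ Df=0,\ f_t\le0\quad\Longrightarrow\quad D^2f\text{ has at least $k+2$ negative eigenvalues.}
\end{equation}
Indeed, at such a point $\mp u^\sigma_t\ge g(u^\sigma)\ge\epsilon$. As $|u^\sigma_t|\le d$, we have $g(u^\sigma)\neq d+1$, so the point is not $\epsilon$-bad. Therefore $u^\sigma_tD^2u^\sigma$, which is a negative multiple of $D^2f_\pm$, has at least $k+2$ positive eigenvalues.

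Since $Q$ is compact, \eqref{index} persists under $C^2$-small perturbations of $f$. Near $t=0$ we have $Df_\pm\neq0$ on $\{f_\pm=0\}$. So, after a small perturbation supported in $\{t>0\}$, we may assume that zero is a regular value of $f_\pm$, and that $t$ is a Morse function with distinct critical values on the union of the hypersurfaces $W_\pm=\{f_\pm=0\}$. Let
\[
X=Q\cap\{f_+\le0\}\cap\{f_-\le0\}.
\]
We have $f_++f_-<0$ on $Q$, and $f_->0$ on the top and side of $Q$. Hence the boundary of $X$ is as described in (B).

Finally, we apply Morse theory for manifolds with boundary (see, e.g., \cite{L}) to the function $t$, which has no interior critical points. Near a critical point of its restriction to $W_\pm$, that hypersurface is a graph $t=h(x)$, and $D^2h=-D^2f/f_t$ at the point. If $f_t>0$, then $X$ is locally $\{t\le h\}$, and the homotopy type of the sublevel sets of $t$ does not change. If $f_t<0$, then $X$ is locally $\{t\ge h\}$, and a cell is attached whose dimension is the index of $D^2h$. By \eqref{index}, this is at least $k+2$. Thus (B) holds.
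\end{proof}

\section{Hypersurfaces of low entropy}\label{EntSec}
We now deduce Corollary \ref{entropy} from Theorem \ref{refined}. The proofs of Items (1) and (2) use only that $\Sigma$ is $k$-null, so they also justify the examples given before Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{entropy}]
As in \cite{BWa}, we first reduce to a strict inequality. The supremum defining the entropy of a closed hypersurface is attained \cite[Lemma 7.7]{CM1}. So flowing for a short time lowers the entropy, unless $\Sigma$ is a translated and dilated self-shrinker. A closed self-shrinker that is not a round sphere has a small graphical perturbation of lower entropy \cite[Theorem 0.12]{CM1}, and a round sphere has entropy $\Lambda_n<\Lambda_k$. We may therefore assume that $\lambda(\Sigma)<\Lambda_k$.

The nearby parallel hypersurfaces then have entropy less than $\Lambda_k$ as well. So alternative (A) of Theorem \ref{refined} fails for this foliation, (B) holds, and $\Sigma$ is $k$-null. We identify $\Sigma$ with any of the leaves and let $\iota:\Sigma\to X$ be the inclusion. It is an isomorphism on the fundamental group $\pi$, and on homology and cohomology with local coefficients in degrees at most $k$. Moreover, $\iota_*[\Sigma]=0$.

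\smallskip
\emph{Items (1) and (2).} Let $n-k\le j\le k$. By Poincar\'e duality, every class in $H_j(\Sigma;M)$ has the form $\iota^*\alpha\cap[\Sigma]$ with $\alpha\in H^{n-j}(X;M)$. Its image under the injective map $\iota_*$ is $\alpha\cap\iota_*[\Sigma]=0$. This proves Item (1). A product of classes of degree at most $k$ is pulled back from $X$, so it vanishes on $[\Sigma]$. If $\Sigma$ were aspherical, then $X$ would retract onto $\Sigma$, contradicting $\iota_*[\Sigma]=0$. This proves Item (2).

\smallskip
\emph{Item (3).} Suppose that $n\ge2k+3$. Regard $X$ as a cobordism from $W_-$ to $W_+$ that is a product along $X_0$. Choose a Morse function on it that extends the leaf parameter on $X_0$ and whose critical values are ordered by index. Let $W$ be a regular level that separates the critical points of index at most $k+2$ from the others. Then $\partial W$ is a leaf, and $X$ is obtained from $W$ by attaching cells of dimension at least $\min\{k+3,n-k\}=k+3$. Hence $W$ is connected and parallelizable, and $(W,\partial W)$ is $(k+1)$-connected.

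By Wall's theorem \cite{Wall}, if $(W,\partial W)$ is $r$-connected and $r\le\dim W-4$, then $W$ is obtained from a collar of $\partial W$ by attaching handles of index greater than $r$. This applies with $r=k+1$. The dual decomposition has handles of index at most $n-k-1$.

If $n\ge5$, we may apply this with $k=1$, since $\Lambda_k\le\Lambda_1$. Then $\Sigma$ is obtained from a union of spheres by surgeries of codimension at least $3$. So it carries a metric of positive scalar curvature \cite{GL,SY}.

\smallskip
\emph{Item (4).} Let $k=n-2\ge4$, and let $M$ denote an arbitrary $\Z\pi$-module. By Item (1),
\[
H_j(\Sigma;M)=H_j(X;M)=0\qquad\text{for }2\le j\le n-2 .
\]
The group $H^2(\pi;M)$ injects into $H^2(\Sigma;M)\cong H_{n-2}(\Sigma;M)=0$. So $\pi$ has cohomological dimension at most $1$, and it is free by Stallings' theorem \cite{St2}. Let $B$ be a wedge of circles with fundamental group $\pi$, and fix a map $X\to B$ that induces the identity on $\pi$.

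Let $W$ be the component of $W_+$ with boundary $\Sigma$. By Lefschetz duality,
\[
H_{j+1}(X,W_+\cup W_-;M)\cong H^{n+1-j}(X,X_0;M)=0\qquad\text{for }j\ge2 .
\]
Thus $H_j(W;M)$ injects into $H_j(X;M)$, and so it vanishes for $2\le j\le n-2$. We now make $W$ homotopy equivalent to $B$ by two rounds of surgery in its interior.

The surjection $\pi_1(W)\to\pi$ has a kernel that is normally generated by finitely many embedded circles. Surgery on these circles, with framings compatible with a spin structure, gives a spin manifold $W'$ and a map $W'\to B$ that is an isomorphism on $\pi_1$. The trace of the surgery is obtained from $W$ by attaching $2$-cells, and from $W'$ by attaching $n$-cells. So $H_j(W';M)=0$ for $3\le j\le n-2$.

Using the mapping cylinder, regard $(B,W')$ as a finite $2$-connected pair. Its first possibly nonzero homology module
\[
P=H_3(B,W';\Z\pi)\cong H_2(W';\Z\pi)\cong\pi_2(W')
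\]
is finitely presented, and $\operatorname{Tor}_1(P,M)$ is a quotient of $H_4(B,W';M)\cong H_3(W';M)=0$. Hence $P$ is projective. Finitely generated projective modules over the integral group ring of a free group are free \cite{Bass}, so $P$ is free.

Represent a basis of $P$ by disjoint embedded $2$-spheres. Their normal bundles are trivial, as $W'$ is spin. Let $W''$ be the result of surgery on them. The trace is obtained from $W'$ by attaching $3$-cells along a basis of $P$, and from $W''$ by attaching $(n-1)$-cells. Hence $\pi_1(W'')=\pi$ and $H_j(W'';\Z\pi)=0$ for $2\le j\le n-3$. As $n\ge6$ and $\pi_2(\Sigma)=0$, the pair $(W'',\Sigma)$ is $3$-connected. Therefore
\[
H_j(W'';\Z\pi)\cong H^{n+1-j}(W'',\Sigma;\Z\pi)=0\qquad\text{for }j\ge n-2 ,
\]
and $W''$ is homotopy equivalent to $B$.

Embed $B$ in the interior of $W''$ by a homotopy equivalence, and let $U$ be a regular neighborhood of it. Then $U$ is a ball with orientable $1$-handles attached. By general position, excision and duality, $W''\setminus\operatorname{int}U$ is an $h$-cobordism between $\partial U$ and $\Sigma$. The Whitehead group of a free group vanishes \cite{St1}, so the $s$-cobordism theorem shows that $\Sigma$ is diffeomorphic to $\partial U$. This is $\Sph^n$ or a connected sum of copies of $\Sph^{n-1}\times\Sph^1$.
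\end{proof}

\begin{thebibliography}{99}
\bibitem{A} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).
\bibitem{ALM} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).
\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{BSW} R. Bamler, F. Schulze and L. Wang, \emph{Morse resolution of mean curvature flows with cylindrical singularities}, arXiv:2609.18687.
\bibitem{Bass} H. Bass, \emph{Projective modules over free groups are free}, J. Algebra 1 (1964).
\bibitem{BW1} J. Bernstein and L. Wang, \emph{A sharp lower bound for the entropy of closed hypersurfaces up to dimension six}, Invent. Math. 206 (2016).
\bibitem{BW2} J. Bernstein and L. Wang, \emph{A topological property of asymptotically conical self-shrinkers of small entropy}, Duke Math. J. 166 (2017).
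\bibitem{BW3} J. Bernstein and L. Wang, \emph{Closed hypersurfaces of low entropy in $\R^4$ are isotopically trivial}, Duke Math. J. 171 (2022).
\bibitem{BWa} J. Bernstein and S. Wang, \emph{The level set flow of a hypersurface in $\R^4$ of low entropy does not disconnect}, arXiv preprint, January 2018.
\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).
\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).
\bibitem{CCS} O. Chodosh, K. Choi and F. Schulze, \emph{Mean curvature flow with generic initial data II}, arXiv:2302.08409.
\bibitem{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.
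\bibitem{CM1} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I: generic singularities}, Ann. of Math. 175 (2012).
\bibitem{CM2} T. H. Colding and W. P. Minicozzi II, \emph{Level set method; partial regularity in $\R^3$}, arXiv:2611.18988.
\bibitem{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.
\bibitem{EH1} K. Ecker and G. Huisken, \emph{Mean curvature evolution of entire graphs}, Ann. of Math. 130 (1989).
\bibitem{EH2} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).
\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. 33 (1991).
\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
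\bibitem{Ham} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
\bibitem{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017).
\bibitem{HW} O. Hershkovits and B. White, \emph{Sharp entropy bounds for self-shrinkers in mean curvature flow}, Geom. Topol. 23 (2019).
\bibitem{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{I1} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{I2} T. Ilmanen, \emph{Problems in mean curvature flow}, preprint, 2003.
\bibitem{INS} T. Ilmanen, A. Neves and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019).
\bibitem{L} F. Laudenbach, \emph{A Morse complex on manifolds with boundary}, Geom. Dedicata 153 (2011).
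\bibitem{MW} A. Mramor and S. Wang, \emph{Low entropy and the mean curvature flow with surgery}, arXiv:1804.04115.
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem{St1} J. Stallings, \emph{Whitehead torsion of free products}, Ann. of Math. 82 (1965).
\bibitem{St2} J. Stallings, \emph{On torsion-free groups with infinitely many ends}, Ann. of Math. 88 (1968).
\bibitem{Stone} A. Stone, \emph{A density function and the structure of singularities of the mean curvature flow}, Calc. Var. Partial Differential Equations 2 (1994).
\bibitem{SWX} A. Sun, Z. Wang and J. Xue, \emph{Passing through nondegenerate singularities in mean curvature flows}, arXiv:2501.16678.
\bibitem{Wall} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).
\bibitem{W1} B. White, \emph{The topology of hypersurfaces moving by mean curvature}, Comm. Anal. Geom. 3 (1995).
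\bibitem{W2} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
\bibitem{W3} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).
\bibitem{W4} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).
\bibitem{W5} B. White, \emph{Topological change in mean convex mean curvature flow}, Invent. Math. 191 (2013).
\bibitem{W6} B. White, \emph{Subsequent singularities in mean-convex mean curvature flow}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{Zhu} J. J. Zhu, \emph{On the entropy of closed hypersurfaces and singular self-shrinkers}, J. Differential Geom. 114 (2020).
\end{thebibliography}

\end{document}
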